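\documentclass[10pt,a4paper,oneside]{amsart}
\usepackage{amsfonts,amssymb}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem*{remark*}{Remark}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\calD}{\mathcal{D}}
\newcommand{\calL}{\mathcal{L}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\gp}{\mathfrak{p}}
\newcommand{\ov}{\overline}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dv}{div}

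\begin{document}

\title[On the Benoist--Wittenberg threefolds]
{On the stable rationality of the Benoist--Wittenberg threefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}


\keywords{Plane quartic, Jacobian, quadratic twist, conic bundle, stable
rationality, unramified cohomology}

\subjclass[2020]{Primary 14E08; Secondary 14C25, 14H40, 14K15}

\begin{abstract}
Let $F$ be a nonsingular ternary quartic and $\alpha$ a nonsquare. Benoist
and Wittenberg proved that the geometrically rational threefold
$u^2-\alpha v^2=F(x,y,1)$ is not rational, because its intermediate Jacobian
is a quadratic twist of a Jacobian. We show that in general it is not stably
rational either, both over number fields and over $\CC((t))$. The second case
rests on a parity theorem: every symmetric curve on the Jacobian of a very
general plane quartic has even degree.
\end{abstract}

\maketitle

\tableofcontents

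\section{Introduction}

\subsection{Twisted Jacobians}

Let $k$ be a field of characteristic $0$. By the argument of Clemens and
Griffiths \cite{CG}, extended to nonclosed fields by Benoist and Wittenberg
\cite{BW}, the intermediate Jacobian of a smooth projective $k$-rational
threefold is the Jacobian of a (possibly disconnected) curve over $k$. This
condition can hold over $\ov{k}$ and fail over $k$. Indeed, Serre's form of
the Torelli theorem \cite[Appendix]{Lauter} shows that a nontrivial quadratic
twist of the polarized Jacobian of a nonhyperelliptic curve is never a
Jacobian. The first curves to which this applies are the plane quartics.

\subsection{The threefolds of Benoist and Wittenberg}

Let $F\in k[x,y,z]$ be a quartic form defining a nonsingular curve $C$, and
let $\alpha\in k^\times$. We denote by $X_{F,\alpha}$ the conic bundle over
$\PP^2$ with affine equation
$$
u^2-\alpha v^2=F(x,y,1).
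$$
It is rational over $k(\sqrt{\alpha})$, and its intermediate Jacobian is the
twist of $\Jac C$ by this extension.

\begin{theorem}[Benoist and Wittenberg \cite{BW}]
If $\alpha$ is not a square, then $X_{F,\alpha}$ is not $k$-rational. \qed
\end{theorem}

Their basic example is $u^2-\alpha v^2=x^4+y^4+1$. The method gives no
information on $X_{F,\alpha}\times\PP^n$, and this leaves two questions.
\begin{enumerate}
\item Are the threefolds $X_{F,\alpha}$ stably rational, for instance when
$k$ is a number field?
\item Are they stably rational at least when $k$ is a $C_1$ field, such as
$\CC(t)$ or $\CC((t))$?
\end{enumerate}
The Picard group gives no obstruction ($\S$\ref{model}). Moreover, some of
these irrational threefolds are stably rational. If $F=x^3z-f(y,z)$ and
$\alpha=-3$, then $\alpha$ is, up to a square, the discriminant of the cubic
$x^3-f(y,1)$ over $k(y)$, and the theorem of Beauville, Colliot-Th\'el\`ene,
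Sansuc and Swinnerton-Dyer \cite[Th.~1]{BCSS} applies.

The rationality of conic bundles with quartic discriminant is studied further
in \cite{FJSVV}. Other geometrically rational threefolds, in particular some
intersections of two quadrics, have been shown not to be stably rational by
degeneration \cite{HT,CPS}. We know of no such result in the literature for
the threefolds attached to a nonsingular quartic.

\subsection{Stable rationality}

A smooth projective variety $X$ over $k$ is \emph{universally
$\CH_0$-trivial} if the degree map $\CH_0(X_L)\to\ZZ$ is bijective for every
field $L\supset k$. Stably rational varieties, and more generally retract
rational ones, have this property \cite[Lem.~1.5]{CP}. It is preserved by
extension of the base field. We answer both questions in the negative by
showing that it fails.

\begin{theorem}\label{arith}
Let $k$ be a number field.
\begin{enumerate}
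\item Assume that the Galois group of the $28$ bitangents of $C$ is
$\Sp_6(\FF_2)$. There is a set $\Sigma$ of primes of $k$, of positive
density, such that $X_{F,\alpha}$ is not universally $\CH_0$-trivial over
$k_\gp$ whenever $\gp\in\Sigma$ and $\ord_\gp\alpha$ is odd.
\item If $k=\QQ$ and $F=x^4+y^4+z^4$, the same conclusion holds with
$\Sigma$ the set of primes $p\equiv5\pmod 8$.
\item For every nonsquare $\alpha\in k^\times$, there are a prime $\gp$ and a
nonempty $\gp$-adic open set of quartics $F$ for which $X_{F,\alpha}$ is not
universally $\CH_0$-trivial over $k_\gp$.
\end{enumerate}
In all these cases, $X_{F,\alpha}$ is not stably rational over $k$.
\end{theorem}

Thus $u^2-\alpha v^2=x^4+y^4+1$ is not stably rational over $\QQ$ for
$\alpha=5$, nor for any squarefree integer $\alpha$ outside a set of density
$0$.

The proof uses the Brauer group of a del Pezzo surface over the residue
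field. It gives nothing when this field is algebraically closed, so the
second question requires another obstruction. We say that a nonsingular
quartic defined over a subfield $k_0$ of $\CC$ is \emph{admissible} if
\begin{enumerate}
\item[(a)] the Galois group of its bitangents over $k_0$ is $\Sp_6(\FF_2)$;
\item[(b)] its Jacobian has purely toric reduction at some discrete valuation
of $k_0$ of residue characteristic different from $2$.
\end{enumerate}
A very general complex quartic is admissible over the field generated by its
coefficients, and there are many admissible quartics over $\QQ$
($\S$\ref{examples}).

\begin{theorem}\label{geom}
Let $F$ be admissible over $k_0$. Let $k$ be an extension of $k_0$, and let
$\alpha\in k^\times$ have odd order at some discrete valuation of $k$ trivial
on $k_0$. Then $X_{F,\alpha}$ is not universally $\CH_0$-trivial. In
particular, $X_{F,t}$ is stably rational neither over $\CC(t)$ nor over
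$\CC((t))$.
\end{theorem}

We deduce this from the following result, in which a curve is called
\emph{symmetric} if it is stable under $-1$.

\begin{theorem}\label{parity}
Let $(J,\Theta)$ be the Jacobian of an admissible quartic, over an
algebraically closed field containing $k_0$. Then $Z\cdot\Theta$ is even for
every symmetric curve $Z\subset J$.
\end{theorem}

Note that the quartic itself has degree $3$ in $J$. In dimension at least
$4$, Engel, de Gaay Fortman and Schreieder \cite{EGS} proved that every curve
on a very general principally polarized abelian variety has as its class an
even multiple of the minimal class; see also \cite{ES}. Th.~\ref{parity} says
that this parity survives in dimension $3$ for symmetric curves. The closest
earlier result is due to Diaz \cite{Diaz}, who disproved the integral Hodge
conjecture for certain Kummer varieties by means of a theorem of Bloch and
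Esnault. Our proof is a count of fixed points. We do not decide the stable
rationality of every $X_{F,\alpha}$; in particular, our methods say nothing
over $\RR$.

The article is arranged as follows. In Sec.~\ref{conics}, we attach an
unramified class to a family of contact conics and prove Th.~\ref{arith}.
Sec.~\ref{symmetric}, which is independent of it, contains the proof of
Th.~\ref{parity}. In Sec.~\ref{laurent} we prove Th.~\ref{geom} and apply it
to an involution in the Cremona group. The appendix checks that an argument
of Voisin on decompositions of the diagonal holds over a nonclosed field.

\section{Contact conics}\label{conics}

\subsection{The conic bundle}\label{model}

We take for $X=X_{F,\alpha}$ the hypersurface
$$
u^2-\alpha v^2=F(x,y,z)\,w^2
$$
in the $\PP^2$-bundle over $\PP^2$ whose fibre coordinates $u,v,w$ have
weights $2,2,0$. It is smooth since $C$ is. We denote by $q:X\to\PP^2$ the
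projection. Over $k(\sqrt\alpha)$, the divisor $q^{-1}(C)$ is the union of
two surfaces ruled over $C$,
$$
E_\pm:\quad F=0,\quad u=\pm\sqrt\alpha\,v,
$$
and the divisor $w=0$ is the union of two sections. These sections and
$q^*\calO(1)$ form a basis of $\Pic X_{\ov k}$, which is therefore a
permutation module.

\subsection{An unramified class}

We write $(f_1,\dots,f_n)$ for symbols in Galois cohomology with coefficients
in $\ZZ/2$. A form of even degree in $x,y,z$ defines a function modulo
squares, independent of the coordinate used to dehomogenize it. The equation
of $X$ gives
\begin{equation}\label{split}
(\alpha,F)=0\quad\text{in } H^2(k(X),\ZZ/2).
\end{equation}
A class over $k(X)$ is \emph{unramified} if its residue vanishes at each
discrete valuation trivial on $k$. If $X$ is universally $\CH_0$-trivial,
every unramified class comes from $k$ \cite[Th.~2.11]{Merkurjev}. The use of
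such classes in degree $3$ goes back to Colliot-Th\'el\`ene and Ojanguren
\cite{CO}.

Assume that
\begin{equation}\label{contact}
F=aQ_3^2-Q_1Q_2,
\end{equation}
where $a\in k^\times$ and the $Q_i$ are quadratic forms. They have no common
zero, since such a point would be singular on $C$.

\begin{proposition}\label{unram}
The class $\xi=(\alpha,a,Q_1)\in H^3(k(X),\ZZ/2)$ is unramified.
\end{proposition}

\begin{proof}
Since $aQ_1Q_2=(aQ_3)^2-aF$, we have $(aF,aQ_1Q_2)=0$. Multiplying by
$(\alpha)$ and using \eqref{split}, we obtain a second expression
$$
\xi=(\alpha,a,aQ_2).
$$
Let $\nu$ be a discrete valuation of $k(X)$ trivial on $k$, and let $P$ be
its centre on $\PP^2$. If $Q_1(P)\ne0$ or $Q_2(P)\ne0$, then $\xi$ is a
symbol of units. Otherwise $Q_3(P)\neq0$, so that $F$ is a unit whose
reduction is $a$ times a square. Specializing \eqref{split}, we find that
$(\alpha,a)=0$ over the residue field of $\nu$. The residue of $\xi$ is a
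multiple of this class.
\end{proof}

In $\S\S$\ref{good} and \ref{bad}, the field $K$ is a finite extension of
$\QQ_p$ with $p$ odd, $R$ is its ring of integers and $\kappa$ its residue
field. Since $H^3(K,\ZZ/2)=0$, in order to show that $X$ is not universally
$\CH_0$-trivial over $K$ it is enough to show that $\xi\ne0$. We do so by
taking a residue along the extension of the Gauss valuation to
\begin{equation}\label{gauss}
K(X)=K(x,y,v)\bigl(\sqrt{F+\alpha v^2}\,\bigr).
\end{equation}

\subsection{The case of good reduction}\label{good}

Let $S$ be the del Pezzo surface $s^2=F(x,y,z)$, and $\gamma$ the involution
$s\mapsto-s$. We recall some classical facts, see
\cite[Ch.~6 and 8]{Dolgachev}. The class $H$ of the inverse image of a line
is anticanonical. Its orthogonal in the geometric Picard group is a negative
definite root lattice of type $E_7$, on which $\gamma$ acts by $-1$. For each
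root $r$, the linear system $|H+r|$ is a pencil of conics without base point.
Each bitangent of $C$ is the image of two exceptional curves $L$ and
$\gamma L$, with $L+\gamma L=H$, and exceptional curves above distinct
bitangents have intersection number $0$ or $1$. The Galois group acts through
$$
W(E_7)=W^+\times\{\pm1\},
$$
where $W^+$ is the subgroup of determinant $1$. The quotient by $\pm1$ is the
simple group $\Sp_6(\FF_2)$, acting on the bitangents and on the $2$-torsion
of $\Jac C$.

Assume now that $F$ has coefficients in $R$ and nonsingular reduction. Then
$S$ is smooth over $R$, and we denote by $\sigma$ the action of Frobenius on
its geometric Picard group.

\begin{lemma}\label{lift}
Let $r$ be a root with $\sigma r=-r$, and let $a\in R^\times$ be a nonsquare.
There is an identity \eqref{contact} over $R$ such that, on
$S_{\kappa(\sqrt a)}$, the divisor of $Q_1$ is $G+\sigma G$ with
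$G\in|H+r|$.
\end{lemma}

\begin{proof}
On the twisted surface $S':as^2=F$, Frobenius acts by $\sigma\gamma$, which
fixes $H+r$. Since $\kappa$ is finite and
$H^2(S'_\kappa,\calO)=0$, this class comes from a line bundle $\calL$ on $S'$
over $R$. It has no higher cohomology, and its sections have a basis
$e_1,e_2$ over $R$.

We have $\calL\otimes\gamma^*\calL\simeq\calO(2H)$. The exchange of the two
factors corresponds to the natural action of $\gamma$ on $\calO(2H)$, because
both are trivial above the ramification curve. The invariant sections of
$\calO(2H)$ are the quadratic forms, and the anti-invariant ones are the
multiples of $s$. Hence
$$
e_1\,\gamma^*e_1=A,\quad e_2\,\gamma^*e_2=B,\quad
e_1\,\gamma^*e_2=M+cs,\quad e_2\,\gamma^*e_1=M-cs,
$$
with quadratic forms $A,B,M$ and $c\in R$. If $c$ were not a unit, the
function $e_1/e_2$ would be invariant under $\gamma$ on the special fibre,
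which is impossible since $H+r\ne H-r$. The relation $AB=M^2-c^2F/a$ now
gives \eqref{contact} with $Q_1=A$, $Q_2=aB/c^2$ and $Q_3=M/c$. We take for
$G$ the divisor of $e_1$; it is fixed by $\sigma\gamma$.
\end{proof}

\begin{proposition}\label{goodprop}
Assume that $\alpha$ has odd valuation, and that there are roots $r,r'$ with
$$
\sigma r=-r,\qquad \sigma r'=-r',\qquad r\cdot r'\ \text{odd}.
$$
Then $X_{F,\alpha}$ is not universally $\CH_0$-trivial over $K$.
\end{proposition}

\begin{proof}
We may assume that $\alpha$ is a uniformizer. Define $\xi$ by means of
Lem.~\ref{lift}. The Gauss valuation is unramified in \eqref{gauss}, with
residue field $\kappa(S)(v)$, and the residue of $\xi$ is $(a,Q_1)$. If this
residue vanishes, it already vanishes over $\kappa(S)$, so that
$Q_1/z^2=g\cdot\sigma g$ for a function $g$ on $S_{\kappa(\sqrt a)}$. The
divisor $G-\dv z-\dv g$ then has norm $0$. Since the divisors form a
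permutation module, it is equal to $D-\sigma D$ for some divisor $D$. Its
class is $r$, whence
$$
r\cdot r'=D\cdot r'-D\cdot\sigma^{-1}r'=2\,D\cdot r',
$$
a contradiction. Therefore $\xi\neq0$.
\end{proof}

\begin{remark*}
The residue $(a,Q_1)$ belongs to $\Br S_\kappa$. For the description of such
Brauer classes in terms of the Picard lattice, see \cite{KT}.
\end{remark*}

\subsection{Reduction to a pair of conics}\label{bad}

We now exchange the roles of $a$ and $\alpha$.

\begin{proposition}\label{badprop}
Let $\alpha\in R^\times$ be a nonsquare and $a$ a uniformizer. Let
$Q_1,Q_2,Q_3$ be quadratic forms over $R$. Assume that the reductions of
$Q_1$ and $Q_2$ are smooth conics meeting transversally, and that the
reduction of $Q_3$ vanishes at none of their common points. Then
$F=aQ_3^2-Q_1Q_2$ is nonsingular over $K$, and $X_{F,\alpha}$ is not
universally $\CH_0$-trivial. The quartics so obtained form a nonempty open
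set.
\end{proposition}

\begin{proof}
At each node of the special fibre, $Q_1$ and $Q_2$ are relative local
coordinates and the equation is $Q_1Q_2=a\cdot(\text{unit})$. Hence the
generic fibre is smooth.

The Gauss valuation is unramified in \eqref{gauss}. Its residue field is the
function field of the conic over $\kappa(x,y)$ with class
$(\alpha,-Q_1Q_2)$, and the residue of $\xi$ is $(\alpha,Q_1)$. By Witt's
theorem, the only nonzero Brauer class split by this conic is
$(\alpha,-Q_1Q_2)$. Now $\alpha$ is not a square in the function field of
either curve $Q_i=0$ over $\kappa$. So $(\alpha,Q_1)$ is nonzero, being
ramified along $Q_1=0$, and it differs from $(\alpha,-Q_1Q_2)$, being
unramified along $Q_2=0$. Therefore $\xi\ne0$.

The conditions on the $Q_i$ are open, and are satisfied by
$Q_1=xy+z^2$, $Q_2=x^2+y^2+bz^2$, $Q_3=z^2$ for a unit $b$ with $b^2\neq4$ in
$\kappa$; if $\kappa=\FF_3$, take $Q_2=x^2-y^2+z^2$ instead. Finally, three
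ternary quadratic forms without common zero generate an ideal containing all
quartics. Thus the map $(Q_1,Q_2,Q_3)\mapsto F$ is a submersion over $K$ at
the points considered, and it is open.
\end{proof}

\subsection{Number fields}

\begin{proof}[Proof of Th.~\ref{arith}]
(1) The image of $\Gal(\ov k/k)$ in $W(E_7)$ maps onto the perfect group
$\Sp_6(\FF_2)$, so it contains $W^+$. In particular it contains the opposite
of a reflection. This element acts by $-1$ on a root system of type $D_6$,
which contains two roots with odd product. Let $\Sigma$ be the set of odd
primes of good reduction whose Frobenius is conjugate to it. The set $\Sigma$
has positive density by Chebotarev's theorem, and Prop.~\ref{goodprop}
applies.

(2) Let $p\equiv5\pmod 8$. Then $\FF_p$ contains the fourth roots of unity,
and $2$ is not a square in $\FF_p$. The identity
$$
y^4+z^4+(y+z)^4=2\,(y^2+yz+z^2)^2
$$
shows that the $16$ lines $x+\zeta y+\zeta'z=0$, with $\zeta^4=\zeta'^4=1$,
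are bitangents, and that $\sigma$ acts as $\gamma$ on the exceptional curves
above them. Choose such a curve $L_1$ above the first line. Above each of the
other lines, choose the curve $L_i$ disjoint from $L_1$. The $15$ roots
$r_i=L_1-L_i$ satisfy
$$
\sigma r_i=-r_i,\qquad r_i\cdot r_j=L_i\cdot L_j-1\in\{0,-1\}\quad(i\ne j).
$$
They cannot be pairwise orthogonal in a lattice of rank $7$, so
Prop.~\ref{goodprop} applies again.

(3) Apply Prop.~\ref{badprop} at an odd prime inert in $k(\sqrt\alpha)$ at
which $\alpha$ is a unit.
\end{proof}

\section{Symmetric curves on abelian threefolds}\label{symmetric}

In this section $A$ is an abelian variety over an algebraically closed field,
$D$ is a smooth projective connected curve with an involution $\iota$, and
$$
h:D\longrightarrow A,\qquad h\circ\iota=-h,
$$
is a nonconstant morphism. Then $\iota$ is not the identity, and its fixed
points are sent into $A[2]$. For a subset $Y$ of $A[2]$, we put
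$$
N(Y)=\#\{P\in D\mid \iota P=P,\ h(P)\in Y\}\ \bmod 2.
$$
We compute $N(Y)$ for two kinds of subsets, first by topology and then by
degeneration.

\subsection{Fixed points and degree}

Let $A=V/\Lambda$ be a complex abelian variety. An element $x$ of
$\Hom(\Lambda,\ZZ)=H^1(A,\ZZ)$ induces a homomorphism $A\to\RR/\ZZ$, and
hence a linear form $\ov x:A[2]\to\frac12\ZZ/\ZZ=\FF_2$.

\begin{lemma}\label{topo}
For $x,y\in H^1(A,\ZZ)$, we have
$$
N(\{\ov x=\ov y=1\})\equiv\int_Dh^*x\cup h^*y\pmod2.
$$
\end{lemma}

\begin{proof}
The integral is the degree of the map $f=(x,y)\circ h:D\to\RR^2/\ZZ^2$. Let
$B$ be a small closed disc centred at $(\frac12,\frac12)$, with boundary
transverse to $f$. The surface $U=f^{-1}(B)$ is stable under $\iota$, and its
fixed points are those which we want to count. The degree of $f$ is that of
$\partial U\to\partial B$.

Two boundary circles exchanged by $\iota$ have the same degree. On a stable
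boundary circle $\iota$ acts freely, and the degree is odd since the map to
$\partial B$ commutes with the antipodal maps. So $\deg f$ has the parity of
the number of stable boundary circles. Finally, the double cover
$U\to U/\iota$ has nontrivial monodromy around each branch point, and along
exactly those boundary circles of $U/\iota$ which come from stable ones. The
product of all these monodromies is trivial. Hence the number of fixed points
in $U$ and the number of stable boundary circles have the same parity.
\end{proof}

\subsection{Fixed points and toric reduction}

Let $R$ be a complete discrete valuation ring with uniformizer $\pi$, fraction
field $K$ of characteristic $0$, and algebraically closed residue field of
characteristic different from $2$. Let $A$ be an abelian variety over $K$
with purely toric reduction, and let $D,\iota,h$ be defined over $\ov K$. We
denote by $T\subset A[2]$ the $2$-torsion of the identity component of the
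N\'eron model. This subgroup does not change under finite extensions of $K$.
It is maximal isotropic for the Weil pairing of any principal polarization.
We refer to \cite{BLR} for N\'eron models and Picard schemes.

\begin{lemma}\label{toric}
For every coset $Y$ of $T$ in $A[2]$, we have $N(Y)=0$.
\end{lemma}

\begin{proof}
After a finite extension of $K$, we may assume that $D$, $\iota$, $h$, the
fixed points of $\iota$ and the points of $A[2]$ are defined over $K$, and
that the minimal regular model $\calD$ of $D$ is semistable. The genus of $D$
is positive, so $\iota$ extends to $\calD$. Let $\Phi$ be the group of
components of the N\'eron model of $A$. The kernel of $A[2]\to\Phi$ is $T$.
The map $h$ extends to the smooth locus of $\calD$, so that each component
$\Gamma$ of the special fibre determines an element $\varphi(\Gamma)\in\Phi$,
and
\begin{equation}\label{phi}
\varphi(\iota\Gamma)=-\varphi(\Gamma).
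\end{equation}

We first describe the fixed locus of $\iota$ on $\calD$. Since $2$ is
invertible, the action can be linearized at each fixed point. At a smooth
point of the special fibre, it takes the form $(\pi,\tau)\mapsto(\pi,-\tau)$.
Hence no component is fixed pointwise, and the fixed smooth points of the
special fibre are in bijection with the fixed points of $D$. If $\iota$
exchanged the two branches at a node, it would be a reflection there and would
fix a horizontal curve through the node. This curve would be a section, which
is impossible as $\calD$ is regular. Thus $\iota$ preserves both branches at
each fixed node.

Let $\Gamma_1,\Gamma_2$ be the components, possibly equal, carrying the
branches at a fixed node. We claim that
\begin{equation}\label{node}
\varphi(\Gamma_1)=\varphi(\Gamma_2).
\end{equation}
Extend the scalars to $K(\sqrt\pi)$ and blow up the nodes. The group $\Phi$
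embeds in the new group of components, since $A$ is semistable. Our node is
replaced by a rational curve $\Gamma_0$ of self-intersection $-2$, stable
under $\iota$. Let $P_i$ be a section meeting $\Gamma_i$, for $i=0,1,2$. The
divisor $P_1+P_2-2P_0-\Gamma_0$ has degree $0$ on every component. Hence
$P_1+P_2-2P_0$ reduces to the identity component of the N\'eron model of
$\Jac D$, and the same holds for its image $h(P_1)+h(P_2)-2h(P_0)$ in $A$.
This means that
$$
\varphi(\Gamma_1)+\varphi(\Gamma_2)=2\varphi(\Gamma_0).
$$
By \eqref{phi}, all three elements $\varphi(\Gamma_i)$ are killed by $2$, and
\eqref{node} follows.

Let now $c\in\Phi$ be the image of $Y$. Consider the components $\Gamma$
stable under $\iota$ with $\varphi(\Gamma)=c$. By the Riemann--Hurwitz
formula, $\iota$ has an even number of fixed points on the normalization of
each of them. By \eqref{node}, those of these points which lie above nodes
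come in pairs. The others are the reductions of the points counted by $N(Y)$.
\end{proof}

\subsection{Seven isotropic subgroups}

Write the elements of $\FF_2^6$ as pairs $(x,y)$ with $x,y\in\FF_2^3$, the
symplectic form being $x\cdot y'+x'\cdot y$. For each of the seven nonzero
vectors $e\in\FF_2^3$, the subgroup
$$
T_e=\{(x,y)\mid e\cdot x=0,\ y\in\{0,e\}\}
$$
is maximal isotropic. We consider its coset
$$
Y_e=\{(x,y)\mid e\cdot x=1,\ y\in\{0,e\}\}.
$$

\begin{lemma}\label{seven}
The number of sets $Y_e$ containing $(x,y)$ is congruent to
$x_1y_1+x_2y_2+x_3y_3$ modulo $2$.
\end{lemma}

\begin{proof}
If $y\ne0$, only $Y_y$ can contain $(x,y)$, and it does so exactly when
$x\cdot y=1$. If $y=0$, the number in question is $0$ or $4$.
\end{proof}

\begin{proof}[Proof of Th.~\ref{parity}]
Suppose that there is an effective symmetric $1$-cycle of odd degree. By
specialization, there is one defined over $\ov{k_0}\subset\CC$. The components
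exchanged by $-1$ contribute an even amount to the degree. So there is an
irreducible symmetric curve $Z$ of odd degree over $\ov{k_0}$. Let
$h:D\to Z\subset J$ be its normalization, and $\iota$ the involution induced
by $-1$.

By condition (b), there is an embedding $j:\ov{k_0}\to\ov K$, with $K$ as in
Lem.~\ref{toric}, such that $j(k_0)\subset K$ and $J_K$ has purely toric
reduction. It determines a maximal isotropic subgroup $T$ of
$J[2](\ov{k_0})$. For $\sigma\in\Gal(\ov{k_0}/k_0)$, the embedding
$j\circ\sigma$ determines the subgroup $\sigma^{-1}T$. By condition (a), every
maximal isotropic subgroup is obtained in this way. We apply Lem.~\ref{toric}
to the same triple $(D,\iota,h)$ through all these embeddings, and find that
$N$ vanishes on every coset of every maximal isotropic subgroup.

Choose a basis of $H^1(J(\CC),\ZZ)$ in which the class of $\Theta$ is
$\sum x_i\cup y_i$, and identify $J[2]$ with $\FF_2^6$ by the forms
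$\ov x_i,\ov y_i$. Lem.~\ref{topo} and Lem.~\ref{seven} give, modulo $2$,
$$
Z\cdot\Theta=\sum_{i=1}^3\int_Dh^*x_i\cup h^*y_i
\equiv\sum_{i=1}^3N(\{\ov x_i=\ov y_i=1\})
\equiv\sum_{e\ne0}N(Y_e)=0.
$$
This is a contradiction.
\end{proof}

\begin{remark*}
A hyperelliptic curve of genus $3$ has a symmetric embedding of degree $3$ in
its Jacobian, and this Jacobian may well have purely toric reduction. So one
degeneration is not enough, and condition (a) cannot simply be dropped.
\end{remark*}

\subsection{Examples of admissible quartics}\label{examples}

The quartic $F_0=xyz(x+y+z)$ is a stable curve with rational components, in
every characteristic. Hence condition (b) holds for any nonsingular quartic
which reduces to $F_0$ in characteristic different from $2$.

If the coefficients of $F$ are algebraically independent over $\QQ$, let $k_0$
be the field they generate. The order of vanishing at the point $F_0$ of the
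space of quartics is a discrete valuation of $k_0$, which gives (b). Condition
(a) is the classical computation of the Galois group of the bitangents, see
\cite{Harris}. By Hilbert's irreducibility theorem, it follows that for any
odd prime $p$, almost all integral quartics congruent to $F_0$ modulo $p$ are
admissible over $\QQ$.

\section{Comparison of zero-cycles and symmetric curves}\label{laurent}

We now relate the threefold to the curves of Sec.~\ref{symmetric}. A
decomposition of the diagonal of $X_{F,t}$ produces a curve of odd degree on
the Jacobian. Because of the twist, inertia acts on this curve as $-1$, up to
a translation, and its specialization has a symmetric translate.

Let $\Omega$ be an algebraically closed field of characteristic $0$, and
$K=\Omega((t))$. Let $C:F=0$ be a nonsingular quartic over $\Omega$, with
Jacobian $(J,\Theta)$, and let $X=X_{F,t}$. We denote by $\chi$ the quadratic
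character of $K(\sqrt t)/K$. Cohomology is taken over $\ov K$ with
coefficients in $\QQ_2$. We omit Tate twists, as $K$ contains all roots of
unity, and we write $(\ ,\ )$ for the cup product pairing in middle degree.

\subsection{The twist in cohomology}

Let $i_\pm:E_\pm\to X$ be the inclusions and $q_\pm:E_\pm\to C$ the rulings.
We define
$$
\varepsilon_\pm=(i_\pm)_*\,q_\pm^*:H^1(C)\longrightarrow H^3(X).
$$

\begin{lemma}\label{twist}
The map $\varepsilon=\varepsilon_+$ satisfies
$$
\sigma\circ\varepsilon=\chi(\sigma)\,\varepsilon\circ\sigma
\quad(\sigma\in\Gal(\ov K/K)),\qquad
(\varepsilon a,\varepsilon b)_X=-(a,b)_C.
$$
\end{lemma}

\begin{proof}
Since $q^*C=E_++E_-$, the map $\varepsilon_++\varepsilon_-$ factors through
$H^3(\PP^2)=0$. The elements $\sigma$ with $\chi(\sigma)=-1$ exchange $E_+$
and $E_-$, which gives the first formula. A fibre of $q_+$ has intersection
number $0$ with $E_++E_-$ and $1$ with $E_-$. So the normal bundle of $E_+$
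has degree $-1$ on it, and the second formula follows from the
self-intersection formula.
\end{proof}

\subsection{Construction of a symmetric curve}

\begin{proposition}\label{construct}
If $X$ is universally $\CH_0$-trivial over $K$, then $J$ contains a symmetric
curve of odd degree defined over $\Omega$.
\end{proposition}

\begin{proof}
By Prop.~\ref{voisin} in the appendix and Lem.~\ref{twist}, there are smooth
projective connected curves $D_i$ over $K$ and integers $n_i$ such that
\begin{equation}\label{sum}
-(a,b)_C=\sum_in_i\,(\theta_ia,\theta_ib)_{D_i}\qquad(a,b\in H^1(C)).
\end{equation}
Here $\theta_i=\psi_i\circ\varepsilon$, and $\psi_i$ is induced by a cycle of
codimension $2$ on $D_i\times X$ defined over $K$. Consequently $\theta_i$ is
induced by a divisor on $(D_i\times C)_{\ov K}$, and
$\sigma\theta_i=\chi(\sigma)\theta_i\sigma$. The divisor gives a morphism
$h_i:(D_i)_{\ov K}\to J_{\ov K}$ with $h_i^*=\theta_i$ on $H^1(J)=H^1(C)$. On
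each connected component, such a morphism is determined up to translation by
its action on $H^1$. So ${}^\sigma h_i-\chi(\sigma)h_i$ is locally constant.

Let $K_i$ be the field of constants of $D_i$. The $[K_i:K]$ geometric
components of $D_i$ are conjugate, and $h_i^*\Theta$ has the same degree $d_i$
on each of them. Summing \eqref{sum} over the three pairs of a symplectic
basis, we get
$$
\sum_in_i\,[K_i:K]\,d_i=-3.
$$
Fix an index $i$ for which $[K_i:K]$ and $d_i$ are both odd. Let $D$ be a
geometric component of $D_i$, and let $Z=(h_i)_*D$. This is an effective cycle
of odd degree on $J_{\ov K}$. The stabilizer of $D$ has odd index in
$\Gal(\ov K/K)$, so it contains an element $\sigma$ with $\chi(\sigma)=-1$.
For some $c\in J(\ov K)$, the cycle ${}^\sigma Z$ is then the image of $Z$
under $P\mapsto c-P$.

Specialize to $t=0$ in the constant abelian scheme with fibre $J$. We obtain
an effective cycle $Z_0$ of odd degree on $J$ over $\Omega$, and a point
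$c_0\in J(\Omega)$. Since $\sigma$ acts trivially on the residue field, $Z$
and ${}^\sigma Z$ have the same specialization. Hence $Z_0$ is invariant under
$P\mapsto c_0-P$. If $2b=c_0$, the translate of $Z_0$ by $-b$ is symmetric,
and one of its irreducible components is symmetric of odd degree.
\end{proof}

\begin{proof}[Proof of Th.~\ref{geom}]
Multiplying $\alpha$ by a square, we may assume that it is a uniformizer. The
completion of $k$ has a coefficient field containing $k_0$. So there is a
$k_0$-embedding $k\to\Omega((t))$ sending $\alpha$ to $t$, where $\Omega$ is
an algebraically closed field containing $k_0$. If $X_{F,\alpha}$ were
universally $\CH_0$-trivial, Prop.~\ref{construct} would contradict
Th.~\ref{parity}.
\end{proof}

\subsection{An involution in the Cremona group}

A birational action of a finite group on $\CC^n$ is \emph{stably
linearizable} if its product with some linear representation is equivariantly
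birational to a linear representation. Intermediate Jacobians give
obstructions to linearizability \cite{CTT}. Here is a stable counterpart.

\begin{corollary}
If $F$ is admissible, the involution
$$
(x,y,\zeta)\longmapsto\bigl(x,\,y,\,F(x,y,1)/\zeta\bigr)
$$
of $\CC^3$ is not stably linearizable, although its fixed surface
$\zeta^2=F(x,y,1)$ is rational.
\end{corollary}

\begin{proof}
Put $2u=\zeta+F/\zeta$ and $2v=\zeta-F/\zeta$. The involution becomes
$v\mapsto-v$ on the threefold $u^2-v^2=F$, whose twist by
$\CC((\sqrt t))/\CC((t))$ is birational to $X_{F,t}$. The twist of a linear
representation is an affine space, by Hilbert's Theorem 90. A stable
linearization would therefore make $X_{F,t}$ stably rational, contrary to
Th.~\ref{geom}.
\end{proof}

\appendix
\section{}

\subsection{Decomposition of the diagonal and curves}

The following statement and its proof are due to Voisin
\cite[Th.~3.1]{Voisin} over $\CC$. We give the argument because we need the
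curves and the correspondences to be defined over the ground field. Cohomology
is again geometric, with coefficients in $\QQ_2$.

\begin{proposition}\label{voisin}
Let $X$ be a smooth projective geometrically connected threefold over a field
$K$ of characteristic $0$. Assume that $X$ is universally $\CH_0$-trivial.
There are finitely many smooth projective connected curves $D_i$ over $K$,
integers $n_i$, and maps $\psi_i:H^3(X)\to H^1(D_i)$ induced by elements of
$\CH^2(D_i\times_KX)$, such that
$$
(a,b)_X=\sum_in_i\,(\psi_ia,\psi_ib)_{D_i}\qquad(a,b\in H^3(X)).
$$
\end{proposition}

\begin{proof}
Let $z$ be a zero-cycle of degree $1$ on $X$. Over $K(X)$, the generic point
is rationally equivalent to $z$. Hence the diagonal and $X\times z$ have the
same class on $U\times X$, for a dense open set $U$. By Hironaka's theorem,
there is a smooth projective $X'$ with a morphism $\rho:X'\to X$, which is an
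isomorphism above $U$, such that $X'\setminus U$ is a union of smooth surfaces
$S_j$ crossing normally. Let $i_j:S_j\to X'$ be the inclusions. By the
localization sequence, the graph of $\rho$ is rationally equivalent to
$$
X'\times z+\sum_j(i_j\times\mathrm{id})_*Z_j,\qquad Z_j\in\CH^2(S_j\times X).
$$
The first term acts as zero on $H^3(X)$. If $\lambda_j:H^3(X)\to H^1(S_j)$ is
induced by $Z_j$, we get $\rho^*a=\sum_j(i_j)_*\lambda_ja$, and so
$$
(a,b)_X=(\rho^*a,\rho^*b)_{X'}
=\sum_{j,l}\bigl((i_j)_*\lambda_ja,\,(i_l)_*\lambda_lb\bigr)_{X'}.
$$

The term with $j=l$ is the integral over $S_j$ of
$c_1(N_j)\cup\lambda_ja\cup\lambda_jb$, where $N_j$ is the normal bundle. By
Bertini's theorem, $c_1(N_j)$ is the difference of two smooth curves defined
over $K$, and this term has the required form.

For $j<l$, restrict $\lambda_j$ and $\lambda_l$ to the smooth curve
$D=S_j\cap S_l$. The terms with indices $(j,l)$ and $(l,j)$ add up to
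\begin{multline*}
(\lambda_ja,\lambda_lb)_D+(\lambda_la,\lambda_jb)_D\\
=\bigl((\lambda_j+\lambda_l)a,(\lambda_j+\lambda_l)b\bigr)_D
-(\lambda_ja,\lambda_jb)_D-(\lambda_la,\lambda_lb)_D.
\end{multline*}
It remains to split all these curves into connected components over $K$.
\end{proof}

\end{document}
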